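\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bT{{\mathbb T}}
\newcommand\bE{{\mathbb E}}
\newcommand\cG{{\mathcal G}}
\newcommand\cR{{\mathcal R}}
\newcommand\fD{{\mathfrak D}}
\newcommand\ve{\varepsilon}
\newcommand\htop{h_{\mathrm{top}}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Linear response for typical smooth maps]{Linear response for \\ typical smooth maps with large entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

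\begin{abstract}
We study families of $C^\infty$ maps of a compact manifold without assuming hyperbolicity or a dominated splitting. Critical points, neutral periodic points and homoclinic tangencies are allowed. For a typical family, in the sense of prevalence, we prove that the natural invariant measure is Whitney differentiable at almost every parameter where the map mixes at a stretched exponential rate and a recurrence exponent of entropy type exceeds eight times the logarithm of the Lipschitz constant. At these parameters Ruelle's series converges and equals the derivative. The order of differentiability grows linearly with the ratio of the two exponents. This proves a form of a conjecture of Ruelle, with large entropy in place of large stable dimension.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

For a smooth family of maps $T_t$ with natural invariant measures $\mu_t$ and a smooth observable $\phi$, Ruelle's susceptibility function is
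\begin{align}\label{eq:susc}
\Psi_t(z)=\sum_{n=0}^\infty\kappa_n(t)z^n,\qquad
\kappa_n(t)=\int D(\phi\circ T_t^n)(T_tx)\,\partial_tT_t(x)\,d\mu_t(x).
\end{align}
A formal computation says that $\cR_\phi(t)=\int\phi\,d\mu_t$ has derivative $\Psi_t(1)$. For a chaotic map the integrand in \eqref{eq:susc} grows exponentially with $n$, so even the convergence of the series is in question. This paper concerns the validity of the formula $\cR_\phi'(t)=\Psi_t(1)$ for smooth maps with no hyperbolic structure.

Ruelle \cite{Ru97} proved the formula for Axiom A attractors. It has been extended to certain partially hyperbolic maps whose center is close to isometric \cite{Dol04,Zh}, and to skew products with contracting fibers \cite{AB}. Linear response for intermittent interval maps was established in \cite{BT,Kor,BS}, and Lepp\"anen \cite{Lep} treated a family with both a neutral fixed point and a critical point. In these one-dimensional results the perturbation preserves the full branches of the map. Once the orbit of a critical point is allowed to bifurcate, linear response can fail, even in the sense of Whitney \cite{BBS}. We refer to \cite{Bal} for a survey.

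The applications of response theory, such as the climate models that motivate \cite{Lep}, involve systems of high dimension that bifurcate all the time. Linear response is nevertheless observed in them, in agreement with the chaotic hypothesis of Gallavotti and Cohen \cite{GC}; see \cite{WG}. Ruelle \cite{Ru11,Ru18} conjectured an explanation: for a \emph{generic} diffeomorphism with tangencies, the series $\Psi_t(1)$ should converge if the SRB measure is hyperbolic, \emph{mixes exponentially}, and has \emph{large enough stable dimension}. He suggested that the measure is then weakly differentiable. The closest rigorous work that we know of treats discontinuities in place of tangencies. Wormell \cite{Wor} reduced the convergence of the series for Lozi maps to a conjectural conditional mixing property, and Canestrari \cite{Can} obtained linear response for certain discontinuous perturbations of smooth endomorphisms.

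We prove a statement of the shape proposed by Ruelle, for $C^\infty$ maps that need not be invertible. Genericity is understood as prevalence, and large stable dimension is replaced by a condition of large entropy. We obtain the convergence of the series, the Whitney differentiability of $\cR_\phi$, and the equality of the derivative with $\Psi_t(1)$. The hypotheses concern the single map $T_t$. Nothing is assumed about nearby maps, which may for instance have sinks.

\subsection*{Notation and conventions}
The letter $C$ stands for a positive constant that may differ between occurrences. In addition:
\begin{itemize}
\item $M$ is a closed Riemannian manifold, isometrically embedded in some $\bR^D$, and $m$ is its volume. Distances are measured in $\bR^D$.
\item $\pi$ is the nearest point projection from a tubular neighborhood of $M$ onto $M$.
\item $\mu(f)=\int f\,d\mu$.
\item For non-integer $s$, $C^s$ is the H\"older class. $W^{s,2}$ is the $L^2$ Sobolev space.
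\end{itemize}

\subsection{Setting and main result}
Let $U\subset M$ be a non-empty open set, possibly $U=M$. Let $f_t:M\to M$, $t\in[0,1]$, be any family of maps that is jointly $C^\infty$ in $(t,x)$ and satisfies $f_t(\overline U)\subset U$. Choose $\ve_0>0$ so small that $\pi$ is defined within distance $\ve_0$ of $M$, and the closed $\ve_0$-neighborhood $V\subset\bR^D$ of $\bigcup_tf_t(\overline U)$ satisfies $\pi(V)\subset U$.

We perturb the family by a random smooth function. Fix $\psi\in C_c^\infty((-1,1)^D)$ with $0\le\psi\le1$ and $\psi=1$ on $[-\frac34,\frac34]^D$. Set $\psi_{j,c}(x)=\psi(2^jx-c)$, and let $\Gamma_j$ be the finite set of $c\in\bZ^D$ for which $\supp\psi_{j,c}$ meets $M$. Let $\omega_{j,c}\in\bR^D$ be independent random vectors with a common $C^\infty$ density $\mathsf p$ supported in the unit ball. Define
\begin{align}\label{eq:family}
h=\ve\sum_{j\ge1}2^{-j^2}\sum_{c\in\Gamma_j}\omega_{j,c}\,\psi_{j,c},\qquad
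g_t=f_t+h,\qquad T_t=\pi\circ g_t .
\end{align}
For every outcome and every $r$ we have $\|h\|_{C^r}\le C_r\ve$. We fix any $\ve>0$ small enough that $\|h\|_\infty\le\ve_0/2$ for every outcome.

The function $h$ is drawn once. It depends neither on time nor on $t$, so each $T_t$ is a deterministic $C^\infty$ map. Since $(f_t)$ is arbitrary, a property of $(T_t)$ that holds for almost every $h$ is typical in the sense of prevalence \cite{HSY,KH}. In particular it holds for a $C^\infty$ dense set of families.

We use two conditions on a smooth map $T$ with $T(\overline U)\subset U$. The first is convergence to equilibrium.

\begin{itemize}
\item[(M)] There are a probability measure $\mu$ and constants $C_1\ge1$, $\beta\in(0,1]$ such that for all $n\ge0$, $\varphi\in C^1(M)$ and $u\in C_c^1(U)$,
\[
\bigl|m(\varphi\circ T^n\cdot u)-\mu(\varphi)m(u)\bigr|\le C_1e^{-n^\beta/C_1}\|\varphi\|_{C^1}\|u\|_{C^1}.
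\]
\end{itemize}
The measure $\mu$ is then invariant, and we call it the natural measure of $T$. We write $\mu_t$ for the natural measure of $T_t$, and $\cR_\phi(t)=\mu_t(\phi)$.

For the second condition, let $Z\subset M$ be finite. Call a sequence $y_0,\dots,y_{L-1}$ \emph{$(Z,\rho)$-recurrent} if every $y_i$ lies at distance at most $\rho$ from $Z$ or from some $y_{i'}$ with $i'\ne i$. Let $H>0$.

\begin{itemize}
\item[(R$_H$)] There is $C_0\ge1$ such that for all $n\ge2$, $1\le L\le n$ and $Z\subset M$ with $\#Z\le n$,
\[
m\bigl\{x\in U:\ x,Tx,\dots,T^{L-1}x\text{ is $(Z,n^{-C_0})$-recurrent}\bigr\}\le n^{C_0}e^{-HL}.
\]
\end{itemize}
Thus $H$ bounds from below the cost, per unit time, of visiting only places that are prescribed in advance or are visited twice. Proposition \ref{prop:entropy} relates it to standard invariants.

For $s>0$, let $\fD_s=\fD_s(h)$ be the set of $t\in[0,1]$ such that $T_t$ satisfies (M), (R$_H$) and $\sup_U\|DT_t\|\le\Lambda$ for some $\Lambda>1$ and $H$ with
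\begin{align}\label{eq:threshold}
H>8s\log\Lambda .
\end{align}
All constants in these conditions may depend on $h$ and $t$.

\begin{thm}[Linear response]\label{thm:main}
Let $\phi\in C^\infty(M)$. For almost every $h$, the following hold for every $s>0$.
\begin{itemize}
\item[(i)] Up to a Lebesgue null set, $\fD_s$ is a countable union of compact sets $K$, on each of which $\cR_\phi$ coincides with a function $F_K\in C^s[0,1]$.
\item[(ii)] If $s\ge1$, these can be chosen so that for every $t\in K$ there is $C_t>0$ with $|\kappa_n(t)|\le C_te^{-n^\beta/C_t}$ for all $n$, and
\[
F_K'(t)=\sum_{n=0}^\infty\int D(\phi\circ T_t^n)(T_tx)\,\partial_tT_t(x)\,d\mu_t(x).
\]
Here $\beta$ is the exponent in \textup{(M)} for $T_t$. In particular, if $\beta=1$, then $\Psi_t$ is holomorphic in a disc of radius greater than one.
\item[(iii)] If $J\subset\fD_s$ is an interval on which $\Lambda,H,C_0,C_1,\beta$ can be taken independent of $t$, then $\cR_\phi\in W^{s,2}(J)$.
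\end{itemize}
\end{thm}

Part (i) is stated in the sense of Whitney because, in the presence of folds or tangencies, $\fD_s$ is expected to be nowhere dense in general.

To give a sufficient condition for (R$_H$), consider the Bowen balls
\[
B_L(x,r)=\{y\in U:|T^iy-T^ix|\le r\text{ for }0\le i<L\}
\]
and the rate at which their volume shrinks,
\[
\sigma(T)=\lim_{r\to0}\liminf_{L\to\infty}-\frac1L\log\sup_{x\in U}m(B_L(x,r)).
\]
The inequality $\sigma(T)>0$ is a volume version of the exponential shrinking of components, which in dimension one is a form of the topological Collet--Eckmann condition \cite{RL}. Let $\htop(T)$ be the topological entropy of $T$ on $\overline U$.

\begin{prop}\label{prop:entropy}
Condition \textup{(R$_H$)} holds whenever $0<H<\sigma(T)-\frac12\htop(T)$. Hence $\fD_s$ contains every $t$ such that $T_t$ satisfies \textup{(M)} and
\begin{align}\label{eq:pinching}
2\sigma(T_t)-\htop(T_t)>16s\log\Lambda\quad\text{for some $\Lambda>1$ with }\sup\nolimits_U\|DT_t\|\le\Lambda.
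\end{align}
\end{prop}

In a system with many chaotic degrees of freedom, entropy is expected to grow with the size of the system while $\Lambda$ stays bounded. This is the regime that \eqref{eq:threshold} and \eqref{eq:pinching} describe.

\begin{example}\label{ex:open}
Inequality \eqref{eq:pinching} holds on a $C^1$ neighborhood of each of the following maps of a flat torus.
\begin{itemize}
\item[(a)] $T(x,y)=(Ax,S(y))$ on $\bT^{d_1}\times\bT^{d_2}$, for $s<(d_1-d_2)/16$. Here $A\ge2$ is an integer and $S$ is any smooth map with $\sup\|DS\|<A$. It may have neutral fixed points and critical points.
\item[(b)] The same, with $x\mapsto Ax$ replaced by the product of $d_1$ copies of a symmetric hyperbolic automorphism of $\bT^2$ with leading eigenvalue $A$. If $S$ is a diffeomorphism, possibly with homoclinic tangencies, then so is $T$.
\item[(c)] $T(x,y)=(2x,2S(y))$ on $\bT^{d}\times\bT^2$, for $s<\frac{(d+3)\log2-\log A}{16\log 2A}$. Here $S$ is any area-preserving diffeomorphism with $\sup\|DS\|=A\ge2$. No domination between the two factors is required; compare \cite{ACS}.
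\end{itemize}
For typical families in these open sets, condition (M) alone gives the conclusions (i) and (ii).
\end{example}

\begin{remark}
Theorem \ref{thm:main} does not reach the thresholds $\frac12$ or $\frac32$ that Ruelle proposes for the stable dimension, and we do not expect the constant $8$ to be optimal. Taking for $Z$ an orbit segment shows that (R$_H$) forces $H\le\dim M\cdot\log\Lambda$. So part (ii) requires $\dim M>8$, and the one-dimensional results quoted above are not special cases. As in Ruelle's conjecture, mixing is an assumption; see \cite{Dol00,Ts22} for mixing and spectral estimates beyond uniform hyperbolicity. We verify (R$_H$) only through Proposition \ref{prop:entropy} and Example \ref{ex:open}, and we do not prove that $\fD_s$ has positive measure in, say, a lattice of H\'enon maps.
\end{remark}

It is well known that additive noise produces linear response, because derivatives can be moved onto the density of the noise \cite{HM,GG}. The proof makes the frozen perturbation $h$ play this role. Random sums of bump functions were used by Tsujii \cite{Ts05} to obtain generic statistical properties of partially hyperbolic maps. The difficulty that recurrent orbits cause for such perturbations is familiar from the work of Kaloshin and Hunt \cite{KH}. Our argument has three main steps:
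\begin{itemize}
\item[(1)] Suppose that an orbit receives a kick of size $2^{-k}$ and, at most $\ell$ steps later, passes through a bump that it visits only once. Here $\ell$ is a small multiple of $k$. The kick can then be undone by changing the coefficient of that bump. This gives strong cancellation in a second moment over $h$.
\item[(2)] We show that such a bump exists except with probability about $e^{-H\ell}$. A first failure argument cuts the orbit at only two places. As a result, (R$_H$) is needed only for orbits of length at most $3\ell$.
\item[(3)] Estimates for such short orbits survive perturbations of size $2^{-3k/4}$. We can therefore restrict the second moment, by a smooth cutoff, to a neighborhood of the set where (R$_H$) holds. This is why no assumption on nearby maps is needed.
\end{itemize}

\subsection*{Organization of the paper}
Section \ref{sec:isolated} fixes the scales and contains steps (2) and (3). Section \ref{sec:kick} contains step (1). In Section \ref{sec:mollified} we construct smooth approximations of $\cR_\phi$, and in Section \ref{sec:proof} we deduce Theorem \ref{thm:main}. Proposition \ref{prop:entropy} is proved in Appendix \ref{app:a}, and Example \ref{ex:open} is verified in Appendix \ref{app:b}.

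\section{Isolated points of pseudo-orbits}\label{sec:isolated}

Until Section \ref{sec:proof} we fix constants $\Lambda>1$, $H>0$, $C_0\ge1$ and
\[
0<s_2<s_1<\frac{H}{8\log\Lambda}.
\]
Let $\cG$ be the set of pairs $(h,t)$ such that $\sup_U\|DT_t\|\le\Lambda$ and $T_t$ satisfies (R$_H$) with constant $C_0$. This is a Borel set, since the volume in (R$_H$) is upper semicontinuous in $(T,Z)$ and $Z$ ranges over a compact space. We also fix a probability measure $\nu$ with density in $C_c^\infty(U)$.

\subsection{Scales}
Choose $\Lambda_1>\Lambda$, $\gamma\in(0,\frac14)$ and an integer $N\ge1$ such that
\begin{align}\label{eq:choices}
\frac{\gamma H}{\log\Lambda_1}>2s_1,\qquad(\tfrac14-\gamma)(N+1)>2s_1 .
\end{align}
For a large integer $k$ set
\begin{align*}
n_k&=\lfloor\exp(k^{1/4})\rfloor,&\eta&=n_k2^{-k},&\delta&=2^{-3k/4},&\ell&=\Bigl\lfloor\frac{\gamma k\log2}{\log\Lambda_1}\Bigr\rfloor,\\
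j&=\lfloor k^{1/3}\rfloor,&a&=\ve2^{-j^2},&\rho&=4\sqrt D\,2^{-j}.
\end{align*}
Here $n_k$ bounds the length of the orbits and $\eta$ bounds the size of the kicks. We will average only over level $j$ of \eqref{eq:family}, so we write $\Gamma=\Gamma_j$, $\psi_c=\psi_{j,c}$ and $\omega_c=\omega_{j,c}$. The bumps of this level have amplitude $a$, and their supports have diameter less than $\rho/2$. For large $k$,
\begin{align}\label{eq:scales}
n_k,\ a^{-1},\ \rho^{-1},\ \#\Gamma\le2^{o(k)},\qquad
\Lambda_1^\ell\le2^{\gamma k},\qquad 2\le\ell\le n_k-2,\qquad 3\rho\le(3n_k)^{-C_0}.
\end{align}
In Sections \ref{sec:isolated} and \ref{sec:kick}, $k$ is large. The threshold for $k$ and all terms $o(k)$ are uniform in $t$, in the coefficients of $h$, and in the kicks.

\subsection{A smooth cutoff}
Fix $t$ and the coefficients of all levels other than $j$. Write $g_\omega$ and $T_\omega$ for the maps $g_t$ and $T_t$, as functions of $\omega=(\omega_c)_{c\in\Gamma}$ with $|\omega_c|\le1$. Let $\cG_*$ be the set of $\omega$ for which $(h,t)\in\cG$, and assume that $\cG_*\ne\emptyset$.

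Take the indicator of the open $\delta/2$-neighborhood of $\cG_*$ for the norm $\max_c|\omega_c|$. Convolve it, in each variable $\omega_c$, with a smooth probability density rescaled to the ball of radius $\delta/2$. The result is a smooth function $\chi:(\bR^D)^\Gamma\to[0,1]$ such that
\begin{align}\label{eq:chi}
\chi=1\text{ on }\cG_*,\qquad\chi(\omega)>0\implies\operatorname{dist}(\omega,\cG_*)<\delta,\qquad
|\partial_{\omega_c}^\alpha\chi|\le C_\alpha\delta^{-|\alpha|}.
\end{align}

A \emph{pseudo-orbit} with kicks $v_0,v_1,\ldots\in\bR^D$, $|v_l|\le\eta$, is a sequence with $x_0\in U$ and
\[
x_{l+1}=\pi(g_\omega(x_l)+v_l).
\]
It stays in $U$. Changing $\omega$ changes $g_\omega$ by $O(a2^j)=o(1)$ in $C^1$. Since $\cG_*\neq\emptyset$, it follows that for every $\omega$ and every $|v|\le\eta$,
\begin{align}\label{eq:lip}
\text{the derivative of }x\mapsto\pi(g_\omega(x)+v)\text{ has norm at most $\Lambda_1$ on $U$.}
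\end{align}
We also need the following shadowing estimate. If $\omega^0\in\cG_*$, $y_0\in U$ and $y_{l+1}=\pi(g_{\omega^0}(y_l)+u_l)$ with $|u_l|\le2\delta$, then
\begin{align}\label{eq:shadow}
|y_l-T_{\omega^0}^ly_0|\le\rho\qquad\text{for }l\le3\ell.
\end{align}
Indeed, these distances $d_l$ satisfy $d_0=0$ and $d_{l+1}\le\Lambda_1d_l+C\delta$ as long as $d_l\le\rho$, and $3C\delta\ell\Lambda_1^{3\ell}\le2^{-(3/4-3\gamma)k+o(k)}<\rho$.

\subsection{Existence of isolated points}
Let $n\le n_k$. Consider two pseudo-orbits
\[
x_0,\dots,x_{n+\ell}\qquad\text{and}\qquad x_0',\dots,x_n'
\]
of the same map $g_\omega$, with arbitrary fixed kicks $(v_l)$ and $(v_l')$. The points $x_0$ and $x_0'$ have law $\nu$, and $x_0,x_0',\omega$ are independent.

For $b\le\tau\le n+\ell$, call the index $b$ \emph{$\tau$-isolated} if $x_b$ is at distance greater than $\rho$ from every $x'_l$ and from every $x_l$ with $l\le\tau$, $l\ne b$. Call it \emph{isolated} if it is $(n+\ell)$-isolated.

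\begin{lem}\label{lem:isolated}
The probability that $\chi(\omega)>0$ and some $\ell$ consecutive indices are all non-isolated is at most $2^{o(k)}e^{-H\ell}$.
\end{lem}

\begin{proof}
\noindent\textbf{Step 1:} \emph{a short recurrent segment.} Suppose that the event occurs. Let $\tau$ be the least integer such that $[0,\tau]$ contains an interval $I$ of $\ell$ indices, none of which is $\tau$-isolated. By minimality,
\begin{align}\label{eq:minimal}
\text{any $\ell$ consecutive indices in $[0,\tau-1]$ include a $(\tau-1)$-isolated one.}
\end{align}
The index $\tau$ is not $\tau$-isolated. This is clear if $\tau\in I$. Otherwise $I$ contains an index $b$ that is $(\tau-1)$-isolated but not $\tau$-isolated, so that $|x_\tau-x_b|\le\rho$.

Let $p$ be the largest $(\tau-1)$-isolated index below $I$, with $p=-1$ if there is none. Let $q$ be the smallest $(\tau-1)$-isolated index above $I$, with $q=\tau+1$ if there is none. By \eqref{eq:minimal}, the number $L=q-p-1$ satisfies $\ell\le L\le3\ell$.

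No index strictly between $p$ and $q$ is $\tau$-isolated. If $q<\tau$, none of the corresponding points is within $\rho$ of $x_q$. Therefore
\begin{align}\label{eq:Z}
x_{p+1},\dots,x_{q-1}\text{ is $(Z,\rho)$-recurrent,}\qquad
Z=\{x'_l\}_{l\le n}\cup\{x_l\}_{l\le p}\cup\{x_l\}_{q<l\le\tau}.
\end{align}

\noindent\textbf{Step 2:} \emph{two cuts.} Assume first that $p\ge0$ and $q<\tau$. Choose $c,c'\in\Gamma$ with $\psi_c(x_p)=\psi_{c'}(x_q)=1$. Among the points $x_0,\dots,x_{\tau-1},x'_0,\dots,x'_n$,
\begin{align}\label{eq:private}
\text{only $x_p$ lies in $\supp\psi_c$, and only $x_q$ lies in $\supp\psi_{c'}$.}
\end{align}
In particular $c\ne c'$. There are at most $2^{o(k)}$ choices of $(\tau,p,q,c,c')$, so we may fix one. We also fix $x_0$, $x_0'$ and all coefficients except $\omega_c$ and $\omega_{c'}$.

Let $g^*$ be the map $g_\omega$ with $\omega_c=\omega_{c'}=0$. Define starred sequences with the same initial points and kicks, using $g^*$ at every step except two:
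\[
y=x^*_{p+1}=\pi\bigl(g^*(x_p^*)+v_p+a\omega_c\bigr),\qquad
y'=x^*_{q+1}=\pi\bigl(g^*(x_q^*)+v_q+a\omega_{c'}\bigr).
\]
On the event under consideration, \eqref{eq:private} shows by induction that the starred sequences agree with $x_0,\dots,x_\tau$ and $x_0',\dots,x_n'$.

The point $x_p^*$ is now fixed, and $x_q^*$ depends only on $\omega_c$. Since $\pi$ is a submersion, the law of $y$ is at most $Ca^{-D}m$, and so is the conditional law of $y'$ given $\omega_c$. Hence the law of $(y,y')$ is at most $2^{o(k)}m\otimes m$. Moreover, the starred version of the set $Z$ in \eqref{eq:Z} is a function $Z(y')$ of $y'$ alone, and it has at most $3n_k$ elements.

\noindent\textbf{Step 3:} \emph{comparison with a map in $\cG_*$.} We may assume that $\chi(\omega)>0$ for some values of $\omega_c,\omega_{c'}$. By \eqref{eq:chi}, there is $\omega^0\in\cG_*$ within $\delta$ of $\omega$ in all the other coordinates. We fix it independently of $\omega_c,\omega_{c'}$.

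Outside $\supp\psi_c\cup\supp\psi_{c'}$ we have $|g^*-g_{\omega^0}|\le2^Da\delta\le\delta$, and $\eta\le\delta$. By \eqref{eq:private}, the estimate \eqref{eq:shadow} applies to the segment in \eqref{eq:Z}. So on our event,
\[
y,\ T_{\omega^0}y,\ \dots,\ T_{\omega^0}^{L-1}y\quad\text{is $(Z(y'),3\rho)$-recurrent.}
\]
By (R$_H$) and \eqref{eq:scales}, for each $y'$ the set of such $y\in U$ has volume at most $(3n_k)^{C_0}e^{-H\ell}$. Integration over $y'$ gives the required bound.

If $p=-1$, omit the cell $c$ and do not fix $x_0$. The point $y=x_0$ then has law $\nu\le Cm$. If $q=\tau+1$, omit $c'$ and $y'$, so that $Z$ is fixed. The argument is otherwise unchanged.
\end{proof}

\section{Cancellation for a single kick}\label{sec:kick}

Let $0\le i<n\le n_k$. Fix kicks $|v_l|\le\eta$ for $l<n$, $l\ne i$, and regard $v_i=v$ as a variable. Let $w:M\to[-1,1]$ be a Borel function. Let $\vartheta$ be a signed measure on $\{|v|\le\eta\}$ of total variation at most one such that
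\begin{align}\label{eq:moments}
\int v^\alpha\,d\vartheta(v)=0\qquad\text{for }0\le|\alpha|\le N .
\end{align}
None of these data may depend on $h$. With $x_0,\dots,x_n$ the corresponding pseudo-orbit, put
\[
I=\iint w(x_i)\,\phi(x_n)\,d\vartheta(v)\,d\nu(x_0).
\]

\begin{lem}[Cancellation]\label{lem:kick}
For all large $k$ and all $t\in[0,1]$, $\ \bE\bigl[\mathbf 1_\cG(h,t)\,I^2\bigr]\le2^{-2s_1k}$.
\end{lem}

\begin{proof}
Condition on the levels other than $j$. We may assume that $\cG_*\neq\emptyset$, and it suffices to bound the average $\bE_\omega[\chi I^2]$ over $\omega$. Write $I^2$ as an integral over two pseudo-orbits, with initial points $x_0,x_0'$ and variable kicks $v,v'$. The integrand is
\[
G=w(x_i)\phi(x_n)\,w(x'_i)\phi(x'_n).
\]
Extend the first pseudo-orbit to time $n+\ell$ with zero kicks.

\noindent\textbf{Step 1:} \emph{a partition of unity.} Let $\zeta:\bR^D\to[0,1]$ be smooth, with $\zeta(y)=0$ for $|y|\le\rho/2$, $\zeta(y)=1$ for $|y|\ge\rho$, and $|\partial^\alpha\zeta|\le C_\alpha\rho^{-|\alpha|}$. Let $\xi\in C_c^\infty((-\frac34,\frac34)^D)$ be a non-negative function whose integer translates sum to one, and put $\xi_c(x)=\xi(2^jx-c)$. For $i<b\le i+\ell$ and $c\in\Gamma$ define
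\[
W_b=\prod_{l\le n+\ell,\ l\ne b}\zeta(x_b-x_l)\prod_{l\le n}\zeta(x_b-x'_l),\qquad
W_{b,c}=\xi_c(x_b)\,W_b\prod_{i<b'<b}(1-W_{b'}).
\]
Then
\begin{align}\label{eq:partition}
1=\prod_{b=i+1}^{i+\ell}(1-W_b)+\sum_{b=i+1}^{i+\ell}\sum_{c\in\Gamma}W_{b,c}.
\end{align}
If $b$ is isolated, then $W_b=1$. Applying Lemma \ref{lem:isolated} for each pair $v,v'$, we see that the first term of \eqref{eq:partition} contributes at most $2^{o(k)}e^{-H\ell}$ to $\bE_\omega[\chi I^2]$.

\noindent\textbf{Step 2:} \emph{a change of variable.} Fix $b,c,x_0,x_0',v'$ and all coefficients except $\omega_c$. We will bound
\[
J=\iint\chi(\omega)\,W_{b,c}\,G\ \mathsf p(\omega_c)\,d\omega_c\,d\vartheta(v).
\]
Let $g^*$ be the map $g_\omega$ with $\omega_c=0$. Given $v$ and $z\in V$, define starred sequences with the same initial points and kicks, using $g^*$ at every step except that $x^*_{b+1}=\pi(z)$. Let $(W_{b,c}G)^*(v,z)$ be the value of $W_{b,c}G$ on these sequences. We claim that
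\begin{align}\label{eq:star}
W_{b,c}\,G=(W_{b,c}G)^*(v,z)\qquad\text{for}\quad z=g^*(x_b^*)+v_b+a\omega_c .
\end{align}
Suppose that $W_{b,c}$ is non-zero on the original sequences, or on the starred ones. On those sequences, $\psi_c$ equals $1$ at the point with index $b$ of the first sequence and vanishes at every other point. So they satisfy both recursions, and the starred and original sequences coincide. In the remaining case both sides of \eqref{eq:star} are zero.

Since $x_b^*$ depends neither on $z$ nor on $\omega_c$, we may use $z$ as the variable of integration. This gives
\[
J=\int_V\int Q(v,z)\,d\vartheta(v)\,dz,\qquad
Q(v,z)=a^{-D}\,\mathsf p(\omega_c)\,\chi(\omega)\,(W_{b,c}G)^*(v,z),
\]
where now $\omega_c=a^{-1}\bigl(z-g^*(x_b^*)-v_b\bigr)$.

\noindent\textbf{Step 3:} \emph{smoothness in the kick.} For fixed $z$, the only points that depend on $v$ are $x^*_{i+1},\dots,x_b^*$. Each is obtained from $v$ by composing at most $\ell$ smooth maps, whose derivatives of each order are uniformly bounded. All of these maps but the first satisfy \eqref{eq:lip}. By the chain rule and induction on the order,
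\[
|\partial_v^\alpha x_l^*|\le C_\alpha\bigl(\ell\Lambda_1^\ell\bigr)^{|\alpha|},\qquad i<l\le b,\quad|\alpha|\ge1.
\]
The function $Q$ is built from at most $2^{o(k)}$ factors, all but a bounded number of which take values in $[0,1]$. The factor $w(x_i^*)$ does not depend on $v$. Each derivative of $\chi$ costs a factor $C\delta^{-1}$, by \eqref{eq:chi}. The other losses are bounded powers of $a^{-1}$, $\rho^{-1}$ and $n_k$. Hence $Q$ is smooth in $v$, and
\[
|\partial_v^\alpha Q|\le2^{o(k)}\bigl(\Lambda_1^\ell/\delta\bigr)^{N+1}\qquad\text{for }|\alpha|=N+1,\ |v|\le\eta .
\]
By Taylor's theorem and \eqref{eq:moments},
\[
|J|\le2^{o(k)}\bigl(\eta\Lambda_1^\ell/\delta\bigr)^{N+1}\le2^{-(1/4-\gamma)(N+1)k+o(k)}.
\]

\noindent\textbf{Conclusion:} Integrate over the fixed variables and sum over the at most $2^{o(k)}$ pairs $(b,c)$. This yields
\[
\bE_\omega[\chi I^2]\le2^{o(k)}\bigl(2^{-\gamma kH/\log\Lambda_1}+2^{-(1/4-\gamma)(N+1)k}\bigr),
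\]
and the lemma follows from \eqref{eq:choices}.
\end{proof}

\section{Regularity properties of the mollified response}\label{sec:mollified}

We will insert a mollifier at each of $n_k$ steps. It needs vanishing moments, so it cannot be positive. To control the product, we keep its $L^1$ norm very close to one.

\begin{lem}\label{lem:kernel}
There are $\theta_k\in C_c^\infty(\bR^D)$, supported in $\{|v|\le n_k2^{-k}\}$, such that $\int\theta_k=1$, $\int v^\alpha\theta_k\,dv=0$ for $1\le|\alpha|\le N$, and
\[
\|\theta_k\|_{L^1}\le1+\frac{C}{n_k},\qquad\|\partial^\alpha\theta_k\|_{L^1}\le C_\alpha2^{k|\alpha|},\qquad\|\theta_k\|_{C^2}\le C2^{k(D+2)}.
\]
\end{lem}

\begin{proof}
For $1\le|\alpha|\le N$ choose a smooth function $q_\alpha$, supported in the unit ball, with $\int v^{\alpha}q_\alpha\,dv=1$ and $\int v^{\alpha'}q_\alpha\,dv=0$ for all other $0\le|\alpha'|\le N$. Put
\[
\Theta_k(v)=\mathsf p(v)-\sum_{1\le|\alpha|\le N}\Bigl(\int u^\alpha\mathsf p(u)\,du\Bigr)n_k^{-|\alpha|-D}q_\alpha(v/n_k).
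\]
The sum has integral zero, cancels the moments of $\mathsf p$ of orders $1$ to $N$, and has $L^1$ norm $O(1/n_k)$. Take $\theta_k(v)=2^{kD}\Theta_k(2^kv)$.
\end{proof}

For $1\le n\le n_k$, let $x_0,\dots,x_n$ be the pseudo-orbit with kicks $v_0,\dots,v_{n-1}$, and define
\[
R_{k,n}(t)=\iint\phi(x_n)\prod_{l<n}\theta_k(v_l)\,dv_l\ d\nu(x_0),\qquad R_{\infty,n}(t)=\nu(\phi\circ T_t^n).
\]
For fixed $n$, the measures $\theta_k^{\otimes n}$ have mass one, bounded variation and shrinking supports. So $R_{k,n}\to R_{\infty,n}$ in $C^1[0,1]$ as $k\to\infty$.

In the variables $z_0=x_0$ and $z_{l+1}=g_t(x_l)+v_l$,
\[
R_{k,n}(t)=\iint\phi(\pi z_n)\prod_{l<n}\theta_k\bigl(z_{l+1}-g_t(\pi z_l)\bigr)\,dz_{l+1}\ d\nu(z_0).
\]
Derivatives in $t$ now fall only on the kernels. Integrating first in $z_n$, then in $z_{n-1}$, and so on, and using $\|\theta_k\|_{L^1}^{n_k}\le C$, we get for every $h$
\begin{align}\label{eq:smooth}
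\|\partial_t^rR_{k,n}\|_\infty\le C_r(n_k2^k)^r,\qquad r\ge0,\quad n\le n_k.
\end{align}

Next we approximate the coefficients $\kappa_n$. Write $\nu_i=(T_t^i)_*\nu$ and
\[
\kappa_{n,i}=\int D(\phi\circ T_t^n)(T_tx)\,\partial_tT_t(x)\,d\nu_i(x).
\]
By the chain rule,
\begin{align}\label{eq:finite_formula}
R_{\infty,n}'(t)=\sum_{l=0}^{n-1}\kappa_{l,\,n-1-l}.
\end{align}
The integrand in $\kappa_{n,i}$ equals $D(\phi\circ T_t^n\circ\pi)(g_t(x))\,\partial_tf_t(x)$. Mollifying this derivative and integrating by parts, we find that $\kappa_{n,i}=\lim_{k\to\infty}\kappa^{(k)}_{n,i}$, where
\begin{align}\label{eq:kappa_k}
\kappa_{n,i}^{(k)}=-\iint\phi\bigl(T_t^n\pi(g_t(x)+v)\bigr)\,D\theta_k(v)\,\partial_tf_t(x)\,dv\,d\nu_i(x).
\end{align}
We collect the errors at scale $k$ in
\[
\Delta_k(t)=\max_{n\le n_k}|R_{\infty,n}(t)-R_{k,n}(t)|+2^{-k}\max_{i+n<n_k}\bigl|\kappa^{(k+1)}_{n,i}-\kappa^{(k)}_{n,i}\bigr|.
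\]
Let $\cG(h)=\{t:(h,t)\in\cG\}$.

\begin{lem}\label{lem:errors}
For almost every $h$,
\[
\sum_k2^{2s_2k}\int_{\cG(h)}\Delta_k(t)^2\,dt<\infty,
\]
where the sum is over all large $k$. In particular, for almost every $t\in\cG(h)$ we have $\Delta_k(t)\le2^{-s_2k}$ for all sufficiently large $k$.
\end{lem}

\begin{proof}
Let $\delta_0$ be the Dirac mass at the origin, and identify $\theta_k$ with the measure $\theta_k\,dv$. Then
\[
\delta_0^{\otimes n}-\theta_k^{\otimes n}=\sum_{i=0}^{n-1}\delta_0^{\otimes i}\otimes(\delta_0-\theta_k)\otimes\theta_k^{\otimes(n-1-i)}.
\]
The measure $\delta_0-\theta_k$ has bounded variation and satisfies \eqref{eq:moments}. Apply Lemma \ref{lem:kick} with $w=1$ for each value of the later kicks, and integrate over these by Minkowski's inequality. This gives
\[
\bE\bigl[\mathbf 1_\cG\,|R_{\infty,n}(t)-R_{k,n}(t)|^2\bigr]\le Cn_k^22^{-2s_1k}.
\]

By \eqref{eq:kappa_k}, the quantity $2^{-k}(\kappa_{n,i}^{(k+1)}-\kappa_{n,i}^{(k)})$ is a sum of $D$ bounded multiples of integrals $I$ as in Section \ref{sec:kick}. In each of them the final time is $i+n+1$, the other kicks vanish, $w$ is a multiple of a coordinate of $\partial_tf_t$, and $\vartheta$ is a multiple of a first partial derivative of $2^{-k}(\theta_{k+1}-\theta_k)$. This measure satisfies \eqref{eq:moments}. It is supported in $\{|v|\le\eta\}$ because $n_{k+1}\le2n_k$.

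Bounding the maxima by sums, we obtain $\bE[\mathbf 1_\cG\Delta_k^2]\le Cn_k^32^{-2s_1k}$ for every $t$. Since $s_2<s_1$, the series in the statement has finite expectation.
\end{proof}

The last lemma converts smallness on a set into smallness of derivatives near its density points.

\begin{lem}\label{lem:density}
Let $E\subset[0,1]$ be measurable, and let $K\subset(0,1)$ be compact. Assume that $E\cap[t-r,t+r]$ has measure at least $r$ for all $t\in K$ and $r\le r_0$. Fix $\epsilon>0$ and put $r_k=2^{-(1+\epsilon)k}$. Suppose that $u\in C^\infty[0,1]$ satisfies
\[
\|u^{(l)}\|_\infty\le C_l(n_k2^k)^l\quad\text{for all }l\ge0,\qquad|u|\le4\cdot2^{-s_2k}\quad\text{on }E.
\]
If $r_k\le r_0$ and the $r_k$-neighborhood of $K$ lies in $[0,1]$, then on this neighborhood
\[
|u^{(l)}|\le C'_l\,2^{-s_2k}r_k^{-l}\qquad\text{for all }l\ge0,
\]
with constants $C_l'$ independent of $k$ and $u$.
\end{lem}

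\begin{proof}
Fix $l$ and an integer $l'\ge l$ with $\epsilon(l'+1)>s_2$. For $t\in K$ consider $\tilde u(y)=u(t+r_ky)$ on $[-1,1]$. Its derivative of order $l'+1$ is at most $C(n_k2^{-\epsilon k})^{l'+1}\le C2^{-s_2k}$. Hence $\tilde u$ differs from a polynomial $P$ of degree at most $l'$ by $O(2^{-s_2k})$ in $C^{l'}$. So $|P|\le C2^{-s_2k}$ on a subset of $[-1,1]$ of measure at least one.

By the Remez inequality, the supremum of $|P|$ over $[-1,1]$ is at most $C(l')$ times its supremum over any such subset. All norms on polynomials of degree at most $l'$ are equivalent. Therefore $\|\tilde u\|_{C^{l'}}\le C2^{-s_2k}$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $h$ such that Lemma \ref{lem:errors} holds for all admissible rational values of $\Lambda,H,C_0,s_1,s_2$. Almost every $h$ has this property. Let $s>0$. Condition (R$_H$) becomes weaker when $H$ decreases or $C_0$ increases. So $\fD_s$ is the union, over such rational values with $s_2>s$, of the sets
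\[
E=\{t\in\cG(h):T_t\text{ satisfies (M)}\}.
\]
These are Borel sets, because (M) with given constants is a closed condition on $t$. It suffices to treat one of them. Choose $\epsilon>0$ with $(1+\epsilon)s<s_2$, and let $r_k$ be as in Lemma \ref{lem:density}.

\subsection{Whitney regularity}
Put $R_k=R_{k,n_k}$ and $u_k=R_{k+1}-R_k$. For $t\in E$, condition (M) gives
\begin{align}\label{eq:approx}
|\cR_\phi(t)-R_k(t)|\le\Delta_k(t)+CC_1e^{-n_k^\beta/C_1},
\end{align}
and the last term decays faster than any exponential in $k$. By Lemma \ref{lem:errors}, almost every point of $E$ belongs to one of the sets
\[
E_{k_0}=\bigl\{t\in E:\ \Delta_k(t)\le2^{-s_2k}\text{ and }|\cR_\phi(t)-R_k(t)|\le2\cdot2^{-s_2k}\text{ for all }k\ge k_0\bigr\}.
\]
By the Lebesgue density theorem and Egorov's theorem, $E_{k_0}$ is, up to a null set, a countable union of compact sets $K$ such that the pair $E_{k_0},K$ satisfies the hypothesis of Lemma \ref{lem:density}. Fix such a $K$.

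We have $|u_k|\le4\cdot2^{-s_2k}$ on $E_{k_0}$. By \eqref{eq:smooth}, Lemma \ref{lem:density} applies to $u_k$ for all $k\ge k_1$, if $k_1$ is large. Let $\chi_k$ be a smooth function equal to $1$ near $K$, supported in the $r_k$-neighborhood of $K$, with $|\chi_k^{(l)}|\le C_lr_k^{-l}$. Leibniz's rule, and interpolation if $s$ is not an integer, give
\[
\|\chi_ku_k\|_{C^s}\le C2^{-s_2k}r_k^{-s}=C2^{-(s_2-(1+\epsilon)s)k}.
\]
Therefore the series
\[
F_K=R_{k_1}+\sum_{k\ge k_1}\chi_ku_k
\]
converges in $C^s[0,1]$. On $K$ it equals $\lim_kR_k=\cR_\phi$. This proves (i).

\subsection{Convergence of Ruelle's series}
Let $s\ge1$, so that $s_2>1+\epsilon$. Fix $t\in K$. The constants in this subsection may depend on $t$. We claim that
\begin{align}\label{eq:kappa_bound}
|\kappa_{n,i}|\le Ce^{-n^\beta/C}\quad\text{for all }n,i\ge0,\qquad\lim_{i\to\infty}\kappa_{n,i}=\kappa_n(t).
\end{align}

The integrand in the definition of $\kappa_{n,i}$ has $C^1$ norm at most $C^{n+1}$. So (M) gives
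\begin{align}\label{eq:kappa_late}
|\kappa_{n,i}-\kappa_n(t)|\le C^{n+1}e^{-i^\beta/C_1}.
\end{align}
This proves the limit in \eqref{eq:kappa_bound}, and the bound for any bounded range of $n$. For $i\ge i(n):=\lceil n^{2/\beta}\rceil$ and large $n$, the right side of \eqref{eq:kappa_late} is at most $e^{-n}$. It therefore suffices to prove the bound for large $n$ and $i\le i(n)$.

Fix $x\in U$ in \eqref{eq:kappa_k}. Push the signed measure $D\theta_k(v)\,\partial_tf_t(x)\,dv$ forward by the submersion $v\mapsto\pi(g_t(x)+v)$. The result has total mass zero. Its density is obtained by integrating along the fibers of $\pi$, so it belongs to $C_c^1(U)$ and has norm at most $C2^{k(D+2)}$. By (M),
\[
|\kappa_{n,i}^{(k)}|\le C2^{k(D+2)}e^{-n^\beta/C_1}.
\]
Take $k(n)=\lfloor n^\beta/(2C_1(D+2))\rfloor$. For large $n$ we have $k(n)\ge k_0$. We also have $i(n)+n<n_{k(n)}$, because $n_k$ grows faster than any power of $k$. Hence, for $i\le i(n)$,
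\[
|\kappa_{n,i}|\le\bigl|\kappa_{n,i}^{(k(n))}\bigr|+\sum_{k\ge k(n)}2^k\Delta_k(t)
\le Ce^{-n^\beta/(2C_1)}+C2^{-(s_2-1)k(n)}.
\]
This proves \eqref{eq:kappa_bound}, and with it the bound on $\kappa_n(t)$ in (ii). By \eqref{eq:finite_formula} and dominated convergence,
\begin{align}\label{eq:limit_derivative}
\lim_{n\to\infty}R'_{\infty,n}(t)=\sum_{n=0}^\infty\kappa_n(t).
\end{align}

\subsection{Identification of the derivative}
Since $\chi_k=1$ near $K$, we have $F_K'(t)=\lim_kR_k'(t)$. Let $k'\ge k\ge k_1$. On $E_{k_0}$, the function $R_{k'+1,n_k}-R_{k',n_k}$ is bounded by $\Delta_{k'+1}+\Delta_{k'}\le2\cdot2^{-s_2k'}$. By \eqref{eq:smooth} and Lemma \ref{lem:density}, applied at scale $k'$, its derivative at $t$ is $O(2^{-(s_2-1-\epsilon)k'})$, uniformly in $k$.

Sum over $k'\ge k$, and recall that $R_{k',n_k}\to R_{\infty,n_k}$ in $C^1$ as $k'\to\infty$. We obtain
\[
|R'_{\infty,n_k}(t)-R_k'(t)|\le C2^{-(s_2-1-\epsilon)k}\to0 .
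\]
Together with \eqref{eq:limit_derivative}, this gives $F_K'(t)=\sum_n\kappa_n(t)$ and proves (ii).

\subsection{Intervals of parameters}
Let $J$ be as in (iii). We can choose the rational constants so that $J\subset\cG(h)$ and $s_2>s$. By Lemma \ref{lem:errors} and \eqref{eq:approx}, $\|\cR_\phi-R_k\|_{L^2(J)}\le C2^{-s_2k}$. Interpolating with \eqref{eq:smooth}, we get for every integer $l>s$
\[
\|u_k\|_{W^{s,2}(J)}\le C\|u_k\|_{L^2(J)}^{1-s/l}\|u_k\|_{W^{l,2}(J)}^{s/l}\le2^{-s_2(1-s/l)k+sk+o(k)}.
\]
For large $l$ this is summable in $k$. So $R_k$ converges to $\cR_\phi$ in $W^{s,2}(J)$, which proves (iii). \qed

\appendix

\section{Proof of Proposition \ref{prop:entropy}}\label{app:a}

We show that at most half of a recurrent segment carries new information, and encode the rest by copying, as in the Lempel--Ziv algorithm \cite{ZL}.

Choose $\sigma'<\sigma(T)$ and $h'>\htop(T)$ with $H<\sigma'-h'/2$. Fix $r>0$ such that $m(B_L(x,3r))\le Ce^{-\sigma'L}$ for all $x\in U$ and $L\ge1$. For each $l\ge1$ there is a set $S_l$, with $\#S_l\le Ce^{h'l}$, such that every orbit segment of length $l$ in $\overline U$ stays within $r$ of the orbit of a point of $S_l$.

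Let $\Lambda_0\ge2$ be a Lipschitz constant of $T$ on $M$. Given $n\ge2$, put
\[
\rho=n^{-C_0},\qquad\tau=\Bigl\lfloor\frac{C_0\log n}{2\log\Lambda_0}\Bigr\rfloor .
\]
If $C_0$ is large, then $4n\rho\Lambda_0^\tau\le r$ and $\tau\ge C_0\log n/(4\log\Lambda_0)$ for all $n\ge2$. The constants $C$ below do not depend on $C_0$. Let $L\le n$ and $\#Z\le n$, and let $x_i=T^ix$, $0\le i<L$, be $(Z,\rho)$-recurrent.

\noindent\textbf{Step 1:} \emph{new indices.} Call $i$ \emph{new} if $x_i$ is at distance greater than $2\rho$ from $Z\cup\{x_0,\dots,x_{i-1}\}$. By recurrence, each new index $i$ has a partner $i'>i$ with $|x_{i'}-x_i|\le\rho$. A partner is not new. Two new indices cannot share a partner, since their points are more than $2\rho$ apart. Hence at most $L/2$ indices are new.

\noindent\textbf{Step 2:} \emph{coding.} Divide $[0,L)$ into blocks from left to right. Let $i$ be the first index not yet covered.
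\begin{itemize}
\item If $i$ is not new, the next block is $[i,i+\tau)\cap[0,L)$. Record a \emph{source}: either a point of $Z$ within $2\rho$ of $x_i$, or an index $i_0<i$ with $|x_{i_0}-x_i|\le2\rho$.
\item If $i$ is new, the next block is the maximal run of new indices starting at $i$. Record its length $l$, and a point of $S_l$ whose orbit stays within $r$ of the block.
\end{itemize}
Two blocks of the second kind are never adjacent, so there are at most $2L/\tau+3$ blocks. The blocks of the second kind have total length at most $L/2$. The number of possible records is therefore at most
\[
(Cn)^{2L/\tau+3}e^{h'L/2}\le n^Ce^{(h'/2+C/C_0)L}.
\]

\noindent\textbf{Step 3:} \emph{points with the same record.} Let $x$ and $x'$ have the same record, and put $d_i=|T^ix-T^ix'|$. On blocks of the second kind, $d_i\le2r$. On a block of the first kind starting at $i$, we have $d_{i+u}\le4\rho\Lambda_0^\tau$ if the source is in $Z$, and $d_{i+u}\le d_{i_0+u}+4\rho\Lambda_0^\tau$ if the source is $i_0$. By induction on the index,
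\[
d_i\le2r+4(i+1)\rho\Lambda_0^\tau\le3r.
\]
Thus the points with a given record lie in a single ball $B_L(x,3r)$.

\noindent\textbf{Conclusion:} The volume in (R$_H$) is at most $n^Ce^{-(\sigma'-h'/2-C/C_0)L}$. For large $C_0$, this is at most $n^{C_0}e^{-HL}$. \qed

\section{Verification of Example \ref{ex:open}}\label{app:b}

Let $\widetilde T$ be a smooth map that is $C^1$ close to the model $T$. Below, $\epsilon>0$ tends to zero with the $C^1$ distance. By Ruelle's inequality \cite{Ru78}, the entropy of an invariant measure is at most the average sum of its positive Lyapunov exponents. With the variational principle, this gives
\begin{align}\label{eq:ruelle}
\htop(\widetilde T)\le\sup_x\sum_i\log^+\mathsf s_i(x),
\end{align}
where $\mathsf s_i(x)$ are the singular values of $D\widetilde T(x)$.

In cases (a) and (b), write points of the universal cover as $(x,y)$, with $x$ in the $d_1$-dimensional subspace expanded by the factor $A$ and $y$ in its orthogonal complement. The lift of $T$ is a product map, and its Lipschitz constant in $y$ is less than $A$. So the lift of $\widetilde T$ sends a pair of points with $|y-y'|\le|x-x'|$ to another such pair, and multiplies $|x-x'|$ by at least $A-\epsilon$. For small $r$, each slice $y=\mathrm{const}$ of a Bowen ball of length $L$ therefore has diameter at most $2r(A-\epsilon)^{1-L}$. By Fubini's theorem,
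\[
\sigma(\widetilde T)\ge d_1\log(A-\epsilon).
\]
At most $d_1+d_2$ singular values exceed one, and each is at most $\Lambda=A+\epsilon$. By \eqref{eq:ruelle}, $\htop(\widetilde T)\le(d_1+d_2)\log(A+\epsilon)$. This gives \eqref{eq:pinching} for $s<(d_1-d_2)/16$ and small $\epsilon$.

In case (c), $\widetilde T$ is a local diffeomorphism with $|\det D\widetilde T|\ge2^{d+2}e^{-\epsilon}$. For small $r$, the map $\widetilde T^{L-1}$ is injective on $B_L(x,r)$. Hence $\sigma(\widetilde T)\ge(d+2)\log2-\epsilon$. The singular values of $DT$ are $2$, repeated $d$ times, together with $2A'$ and $2/A'$ for some $A'\in[1,A]$. By \eqref{eq:ruelle},
\[
\htop(\widetilde T)\le(d+1)\log2+\log A+\epsilon.
\]
With $\Lambda=2A+\epsilon$, this gives \eqref{eq:pinching} in the stated range of $s$.

\end{document}
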